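\documentclass[a4paper,11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\theoremstyle{remark}
\newtheorem{Rk}[The]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Op}{\mathcal{O}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\renewcommand{\phi}{\varphi}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}

\title{\normalsize\textbf{OPERATOR PRODUCT EXPANSION FOR CRITICAL\\
GAUSSIAN FREE FIELD CLUSTERS}}
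\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the scaling limits $\gamma_k$ of the probability that $k$ points lie in one sign cluster of the metric graph Gaussian free field on $\Z^d$, $d=3,4,5$. We prove that they satisfy an \emph{operator product expansion to all orders}. When a group of points shrinks, $\gamma_k$ has a complete asymptotic expansion in powers and logarithms. The exponents form a single discrete set, which depends neither on the points nor on their number, and each coefficient factorizes through a finite-dimensional space of operators. We deduce that the functions $\gamma_k$ are smooth and that the expansion splits into conformal blocks. We also identify the leading operator, and show that the operators form a representation of the conformal algebra which is not completely reducible. The proof uses neither reflection positivity nor exact formulas. Tightness of the number of crossing clusters makes the radial transfer operator nearly compact, uniformly in the mesh, and this property passes to the limit through determinants.
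\end{abstract}

\tableofcontents

\section{Main results}\label{sec:main}

The sign clusters of the Gaussian free field on the metric graph of $\Z^d$ are also the clusters of the loop soup of intensity $1/2$, see \cite{Lup}. They form a critical percolation model which is not mean-field when $d\in\{3,4,5\}$, and much of the picture predicted for it by Werner \cite{Wer} is now proved. The one-arm exponent is $\frac d2-1$, by \cite{DW,DPR1,CD1}. Drewitz, Pr\'evost and Rodriguez \cite{DPR2} showed that the number of macroscopic clusters is tight and that their limits have dimension $\frac d2+1$. Cai and Ding \cite{CD3} showed that the clusters and their multi-point connection probabilities have conformally covariant scaling limits.

Conformal covariance determines the two- and three-point functions up to constants, but from four points on it leaves an arbitrary function of the cross-ratios. The further property that characterizes a conformal field theory is the operator product expansion: seen from far away, a small group of points acts like a combination of local operators, taken from one discrete list. This is the starting point of the conformal bootstrap \cite{PRV}, and \cite{CD3} raises the problem of building a rigorous framework of this kind for the present model.

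Theorem~\ref{the:ope} below establishes the expansion, to all orders, as an asymptotic series. Theorem~\ref{the:blocks} deduces smoothness of the connectivity functions and the decomposition into conformal blocks. Theorem~\ref{the:bottom} describes the bottom of the spectrum.

\medskip

We first fix the setting. Throughout,
\[
d\in\{3,4,5\}\quad\text{and}\quad \Delta=\tfrac{d-2}{2}.
\]
The metric graph $\tilde\Z^d$ is obtained by replacing each edge of $\Z^d$ by a segment, called a cable. Let $\phi$ be the Gaussian free field on $\tilde\Z^d$, with law $\P$. We write $z\lr z'$ if $z$ and $z'$ lie in the same connected component of $\{\phi\ne0\}$. For $x\in\R^d$, let $[x]$ be the closest vertex, with ties broken by a fixed rule. For $U\subset\R^d$, let $\Conf_k(U)$ be the set of $k$-tuples of distinct points of $U$, and let $\Conf(U)=\bigcup_{k\ge1}\Conf_k(U)$.

By \cite[Theorem~1.6]{CD3} for $k\ge3$, and by the two-point formula of \cite{Lup} for $k=2$, the limit
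\begin{equation}\label{eq:gamma}
\gamma_k(x)=\lim_{n\to\infty}n^{k\Delta}\,\P\big([nx_1]\lr\cdots\lr[nx_k]\big)\in(0,\infty)
\end{equation}
exists for all $x\in\Conf_k(\R^d)$. Moreover, for every M\"obius map $f$ which is finite at $x_1,\dots,x_k$,
\begin{equation}\label{eq:cov}
\gamma_k\big(f(x_1),\dots,f(x_k)\big)\prod_{i=1}^k|f'(x_i)|^{\Delta}=\gamma_k(x),
\end{equation}
where $|f'|$ is the conformal factor. In particular there are constants $c_2,C_{\rm DV}>0$ such that
\begin{equation}\label{eq:23}
\gamma_2(x)=c_2|x_1-x_2|^{-2\Delta},\qquad
\gamma_3(x)=C_{\rm DV}\prod_{i<j}|x_i-x_j|^{-\Delta}.
\end{equation}

\subsection{The expansion}

For a matrix $A$ and $r>0$ we write $r^A=\exp(A\log r)$. This is a polynomial in $\log r$ when $A$ is nilpotent.

\begin{The}\label{the:ope}
There is a set $\Sigma\subset\CC$, with finitely many elements in each half-plane $\{\Re\delta\le L\}$, and for each $\delta\in\Sigma$ there are
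\begin{itemize}
\item a non-zero finite-dimensional complex vector space $\Op_\delta$ with a nilpotent endomorphism $N_\delta$,
\item maps $u_\delta:\Conf(\R^d)\to\Op_\delta$ and $v_\delta:\Conf(\R^d\setminus\{0\})\to\Op_\delta^*$, whose images span $\Op_\delta$ and $\Op_\delta^*$,
\end{itemize}
with the following property. For all $k,l\ge1$ and $L\in\R$, as $r\downarrow0$,
\begin{equation}\label{eq:ope}
r^{k\Delta}\gamma_{k+l}(rx,y)=\sum_{\delta\in\Sigma,\ \Re\delta\le L}r^{\delta}\,\big\langle v_\delta(y),\,r^{N_\delta}u_\delta(x)\big\rangle+o(r^L),
\end{equation}
uniformly for $x$ in compact subsets of $\Conf_k(\R^d)$ and $y$ in compact subsets of $\Conf_l(\R^d\setminus\{0\})$.
\end{The}

In the language of field theory, $\Sigma$ is the spectrum and $\Op_\delta$ is the space of local operators of dimension $\delta$. The vector $u_\delta(x)$ collects the Wilson coefficients, and $v_\delta(y)$ is the correlation of an operator placed at the origin with the points $y$. Note that $\Sigma$ and $\Op_\delta$ do not depend on $k$ and $l$. At any given order, all the ways of placing any number of points near the origin are thus described by finitely many parameters. We set $\Op_\delta=\{0\}$ for $\delta\notin\Sigma$, and $\Op=\bigoplus_\delta\Op_\delta$.

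\subsection{Application: conformal blocks and the lowest operators}

We regard a test function $a\in C_c^\infty(\Conf_k(\R^d))$ as a superposition of configurations. A M\"obius map $f$ close to the identity acts on $a$ by moving the points and inserting the weights $|f'(x_i)|^\Delta$ of \eqref{eq:cov}. By differentiation, the conformal algebra $\mathfrak{so}(d+1,1)$ acts on test functions. We give degree $1$ to the generators $P_\mu$ of translations, degree $0$ to those of dilations and rotations, and degree $-1$ to the generators $K_\mu$ of special conformal maps. A non-zero vector in a representation is \emph{primary} if it is annihilated by all $K_\mu$. Its \emph{descendants} are its images under polynomials in the $P_\mu$.

\begin{The}\label{the:blocks}
\begin{enumerate}[(i)]
\item For every $k\ge2$, the function $\gamma_k$ is $C^\infty$ on $\Conf_k(\R^d)$. The maps $u_\delta$ and $v_\delta$ are continuous.
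\item Put $u_\delta(a)=\int a(x)u_\delta(x)\,{\rm d}x$. There is a unique representation of $\mathfrak{so}(d+1,1)$ on $\Op$ such that
\begin{equation}\label{eq:intertwine}
Xu_\delta(a)=u_{\delta+s}(Xa)
\end{equation}
for all $\delta$, all test functions $a$ and all generators $X$ of degree $s$. The space $\Op$ is the direct sum of the generalized eigenspaces of the quadratic Casimir element, and each of these contains a primary vector.
\end{enumerate}
\end{The}

Let $\Pi_c$ be the projection onto the generalized eigenspace of eigenvalue $c$. Replacing $u_\delta$ by $\Pi_cu_\delta$ in \eqref{eq:ope} gives a series whose terms are annihilated, as distributions in $x$, by powers of $\mathcal C-c$, where $\mathcal C$ is the Casimir differential operator. These series are the conformal blocks, possibly logarithmic, and finitely many of them contribute at each order.

\begin{The}\label{the:bottom}
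\begin{enumerate}[(i)]
\item The space $\Op_\Delta$ is one-dimensional, spanned by $\Phi=u_\Delta(0)$, and all other elements of $\Sigma$ have real part larger than $\Delta$. There is $c>0$ such that, for all $k,l\ge1$ and uniformly on compact sets,
\begin{equation}\label{eq:leading}
\gamma_{k+l}(rx,y)=r^{(1-k)\Delta}\big(\alpha(x)\,\gamma_{l+1}(0,y)+O(r^c)\big),\qquad
\alpha(x)=\lim_{z\to\infty}\frac{\gamma_{k+1}(x,z)}{\gamma_2(0,z)}.
\end{equation}
For $k=2$ one has $\alpha(x)=(C_{\rm DV}/c_2)|x_1-x_2|^{-\Delta}$.
\item The descendant $P^2\Phi=\sum_\mu P_\mu^2\Phi\in\Op_{d/2+1}$ is non-zero and primary, and $\Op$ is not completely reducible. The space $\Op_{d/2+1}$ also contains a vector which is not a descendant of $\Phi$.
\end{enumerate}
\end{The}

The dimension $\frac d2+1$ in (ii) coincides with the two-arm exponent found in \cite{CD2}.

\begin{Rk}
\begin{enumerate}[1)]
\item (Earlier work). For reflection positive theories, the expansion is usually derived from the spectral theorem for the dilation operator, see \cite{PRER}. Percolation is instead expected to be a non-unitary, logarithmic theory \cite{Car,VJS}, and Theorem~\ref{the:bottom}(ii) is in line with this. The closest rigorous results are those of Camia and Feng \cite{CF}, who obtained the first terms of such expansions for planar Bernoulli percolation, including a logarithm. We know of no earlier expansion to all orders for the multi-point connectivities of a critical percolation model in dimension three.
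\item (What is not proved). We do not show that the series \eqref{eq:ope} converges, which a numerical bootstrap would need. We do not compute $C_{\rm DV}$, or any element of $\Sigma$ outside $\Delta+\mathbb N$. We do not decide whether $\Sigma$ is real, or whether some $N_\delta$ is non-zero. Finally, we only treat the event that all points lie in one cluster, for which the limit \eqref{eq:gamma} is available.
\end{enumerate}
\end{Rk}

Let us explain the proof of Theorem~\ref{the:ope}. Reveal the field in growing boxes, and record the boundary values together with the way in which boundary vertices are connected inside. This is a Markov chain on a very large space. However, given the field in an annulus, the past influences the future only by deciding which of the clusters crossing the annulus are joined, and which of them carry the inner points. By \cite{DPR2} the number of these clusters is tight, so there are boundedly many possibilities. It follows that the $j$-th exterior power of the transition kernel has a norm which decays faster than exponentially in $j$. The resulting bound on determinants involves only connection probabilities. It therefore passes to the limit, although we never construct a limiting chain. A theorem of Hadamard on Taylor series then turns it into an expansion.

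The determinant estimate goes back to Fredholm \cite{Fre}, and its use for transfer operators to Ruelle \cite{Rue}. The idea that a compactness property should yield an operator product expansion comes from algebraic quantum field theory \cite{HS,Bos}, where compactness is taken as an assumption.

\medskip

Section~\ref{sec:prepa} states the results we quote and proves two Gaussian estimates. Section~\ref{sec:transfer} proves the determinant bound, and Section~\ref{sec:spectral} deduces Theorem~\ref{the:ope}. Theorems~\ref{the:blocks} and~\ref{the:bottom} are proved in Sections~\ref{sec:blocks} and~\ref{sec:bottom}. The letters $c,C$ stand for positive constants whose value may vary. They never depend on the mesh or on the radii of the boxes.

\section{Preliminaries}\label{sec:prepa}

\subsection{Notation and quoted results}

The normalization of $\phi$ does not affect its sign clusters. We take unit conductances, with Dirichlet form $\mathcal E(w)=\sum_{\{z,z'\}}(w(z)-w(z'))^2$, the sum being over edges. The Green function satisfies $g(z,z')\le C|z-z'|^{-2\Delta}$. Deterministic functions on vertices are extended linearly to the cables.

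Let $B(z,R)$ be the box of $\ell^\infty$-radius $R$ in $\Z^d$. We write $B_R=B(0,R)$ and $S_R=\{z\in\Z^d:|z|_\infty=R\}$. Let $\tilde B_R$ be the union of the cables with both endpoints in $B_R$. For $R<R'\le\infty$, let $A(R,R')$ be the union of the cables of $\tilde B_{R'}$ that are not cables of $\tilde B_R$. Thus $\tilde B_R\cap A(R,R')=S_R$. A \emph{crossing cluster} of $A(R,R')$ is a connected component of $\{\phi\ne0\}\cap A(R,R')$ that meets $S_R$ and $S_{R'}$. We denote the number of crossing clusters by $\mathcal N(R,R')$.

For $f:S_R\to\R$ and $|z|_\infty\geq R$, let $h_f(z)=E_z[f(X_H);H<\infty]$, where $X$ is simple random walk and $H$ is the hitting time of $B_R$. By the Markov property, given $\phi$ on $\tilde B_R$ with $\phi=f$ on $S_R$, the field on $A(R,\infty)$ is distributed as
\[
h_f+\psi,\qquad\text{where $\psi$ is the free field on $A(R,\infty)$ vanishing on $S_R$.}
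\]
We call this law $\P^R_f$, or simply $\P_f$. Besides \eqref{eq:gamma} and \eqref{eq:cov}, we use the following three results on sign clusters.
\begin{enumerate}[(P1)]
\item (Lupu \cite{Lup}). Given $|\phi|$, the sign clusters carry independent uniform signs. One can realize $\phi^2/2$ as the occupation field of the metric graph loop soup of intensity $1/2$. The clusters of loops are the components of the set where the occupation field is positive, and this remains true for the loop soup in a subdomain.
\item (\cite[Lemma~B.1]{DPR2}, see \cite{CD1} for $a=0$). For $a\ge0$ and $1\le\rho\le\rho'$,
\[
\P\big(B_\rho\text{ is joined to }S_{\rho'}\text{ in }\{\phi\ge-a\}\big)\le C\rho^\Delta\big(a+(\rho')^{-\Delta}\big).
\]
\item (\cite[Theorem~1.1]{DPR2}). The number of connected components of $\{\phi>0\}\cap\tilde B_R$ with diameter at least $R/4$ is tight as $R\to\infty$.
\end{enumerate}

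We use (P3) in the following form:
\begin{equation}\label{eq:tight}
\text{for each integer }\Lambda\ge7,\text{ the variables }\mathcal N(3R,\Lambda R),\ R\ge2,\text{ are tight under }\P.
\end{equation}
Indeed, cover $S_{5R}$ by boundedly many boxes $B(z,R/2)$ with $z\in S_{5R}$. The boxes $B(z,R)$ lie in $A(3R,\Lambda R)$. Every crossing cluster contains, for one such $z$, a sign cluster of the box $B(z,R)$ with diameter at least $R/4$. Distinct crossing clusters are disjoint, so \eqref{eq:tight} follows from (P3) and symmetry.

\subsection{Gaussian estimates}

Let $\eta$ be the harmonic extension of the values of $\phi$, or of $\psi$, on a set $U$ of vertices. Suppose that $z$ is at $\ell^\infty$-distance at least $2\rho$ from $U$. Then
\begin{equation}\label{eq:subgauss}
\E\Big[\exp\Big(t\rho^\Delta\max_{B(z,\rho)}|\eta|\Big)\Big]\le 2e^{Ct^2},\qquad t\ge0.
\end{equation}
Indeed, for $\phi$ and $z'\in B(z,3\rho/2)$, the variance of $\eta(z')$ is $E_{z'}[g(X_{H_U},z');H_U<\infty]\le C\rho^{-2\Delta}$. For $\psi$ it is smaller. By the mean value inequality, the maximum of $|\eta|$ on $B(z,\rho)$ is at most $C$ times its average on $B(z,3\rho/2)$. Jensen's inequality gives \eqref{eq:subgauss}.

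We measure boundary values by their effect at macroscopic distance:
\[
\|f\|_R=R^\Delta\sup_{|z|_\infty\ge2R}|h_f(z)|,\qquad f:S_R\to\R.
\]
For a function defined on a larger set, $\|\cdot\|_R$ refers to its restriction to $S_R$. The supremum is attained on $S_{2R}$. Hence, by \eqref{eq:subgauss}, each exponential moment of $\|\phi\|_R$ and of $\|\psi\|_{R'}$ is bounded uniformly in $2\le R<R'$.

\begin{Lem}\label{lem:gauss}
There is an integer $\Lambda\ge7$, fixed from now on, such that the following holds for all $R\ge2$ and $f:S_R\to\R$.
\begin{enumerate}[(i)]
\item One has $\|h_f+\psi\|_{\Lambda R}\le\frac12\|f\|_R+\|\psi\|_{\Lambda R}$.
\item The laws of the field on $A(3R,\Lambda R)$ under $\P_f^R$ and $\P_0^R$ are equivalent. The density of either with respect to the other has second moment at most $\exp(C\|f\|_R^2)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) The harmonic extension of $h_f$ from $S_{\Lambda R}$ outwards is $h_f$ itself. A walk started at $|z|_\infty\ge2\Lambda R$ hits $B_{2R}$ with probability at most $C\Lambda^{-2\Delta}$. Hence $\|h_f\|_{\Lambda R}\le C\Lambda^{-\Delta}\|f\|_R$, and we choose $\Lambda$ large.

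(ii) Let $\chi:\Z^d\to[0,1]$ vanish on $B_{2R}$, equal $1$ for $|z|_\infty\ge3R$, and vary by at most $1/R$ along each edge. Then $\chi h_f$ vanishes on $S_R$ and equals $h_f$ on $A(3R,\infty)$. The function $h_f$ is harmonic on the support of $\chi$ and decays like $|z|^{2-d}$. Summation by parts therefore gives
\[
\mathcal E(\chi h_f)=\sum_{\{z,z'\}}(\chi(z)-\chi(z'))^2h_f(z)h_f(z')\le CR^{d-2}\cdot R^{-2\Delta}\|f\|_R^2=C\|f\|_R^2.
\]
Now apply the Cameron--Martin formula to the shifts $\pm\chi h_f$.
\end{proof}

The next lemma accounts for the normalization in \eqref{eq:gamma}. Let $B(z_i,2\rho_i)$, $1\le i\le k$, be disjoint boxes, and let $\mathcal G$ be generated by the field outside their interiors. Let $\eta_i$ be the harmonic extension of the field from the boundary of the $i$-th box, and put
\[
Y_i=\rho_i^\Delta\max_{B(z_i,\rho_i)}|\eta_i|.
\]
Let $\mathsf{Arm}$ be the event that each $z_i$ is joined to the boundary of $B(z_i,\rho_i)$ in $\{\phi\ne0\}$.

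\begin{Lem}\label{lem:arms}
One has $\P(\mathsf{Arm}\,|\,\mathcal G)\le\prod_{i=1}^kC\rho_i^{-\Delta}(1+Y_i)$. The same bound holds under $\P_f^R$ if the boxes do not meet $B_R$.
\end{Lem}

\begin{proof}
Under either measure, given $\mathcal G$, the field in the $i$-th box is $\psi_i+\eta_i$, where the $\psi_i$ are independent free fields with zero boundary values. By symmetry it suffices to bound the probability $p(a)$ that $z_i$ is joined to the boundary of $B(z_i,\rho_i)$ in $\{\psi_i\ge-a\}$, and then to take $a=\rho_i^{-\Delta}Y_i$.

By \eqref{eq:subgauss} there is $C_0$ with $\P(Y_i\le C_0)\ge\frac12$. On this event, which is independent of $\psi_i$, such a connection is also a connection in $\{\phi\ge-a-C_0\rho_i^{-\Delta}\}$. Thus (P2) gives $p(a)\le C(a+\rho_i^{-\Delta})$.
\end{proof}

\section{The radial transfer operator}\label{sec:transfer}

Call $x\in\Conf_k(\R^d)$ \emph{inner} if $|x_i|_\infty\le\frac12$ for all $i$, and $y\in\Conf_l(\R^d)$ \emph{outer} if $|y_i|_\infty\ge4$ for all $i$. For such configurations, with minima over all $i$ and all $j\neq i$, put
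\[
\sep(x)=\min\{1,|x_i-x_j|_\infty\},\qquad \sep(y)=\min\{|y_i|_\infty,|y_i-y_j|_\infty\}.
\]
For $r\in(0,1]$ let
\[
\Gamma_r(x,y)=r^{k\Delta}\gamma_{k+l}(rx,y).
\]
The goal of this section is the following estimate.

\begin{Prop}\label{pro:det}
There are positive numbers $\theta_j$ with $\theta_j^{1/j}\to0$, and constants $C_k$, such that the following holds. Give an inner or outer configuration $x$ of $k$ points the weight $w(x)=C_k\,\sep(x)^{-k\Delta}$. Then for all $j\ge1$, $m\ge0$, all inner $x^1,\dots,x^j$ and all outer $y^1,\dots,y^j$, of any sizes,
\begin{equation}\label{eq:det}
\Big|\det\big(\Gamma_{\Lambda^{-m}}(x^p,y^q)\big)_{p,q\le j}\Big|\le j!\,\theta_j^{\,m}\prod_{p=1}^jw(x^p)w(y^p).
\end{equation}
\end{Prop}

\subsection{A Markov chain across scales}

A \emph{state} at radius $R$ is a triple $s=(f,\pi,\mathsf M)$. Here $f$ is a function $S_R\to\R\setminus\{0\}$, $\pi$ is a partition of $S_R$, and $\mathsf M$ is a non-empty set of blocks of $\pi$, called marked. We give $s$ the weight
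\[
W(s)=\exp(\|f\|_R)\ge1.
\]

Given vertices $z_1,\dots,z_k\in B_R$, the field on $\tilde B_R$ defines a state as follows. The function $f$ is the restriction of $\phi$. Two vertices of $S_R$ are in the same block if they are joined in $\{\phi\ne0\}\cap\tilde B_R$. A block is marked if it is joined in that set to some $z_i$. If some $z_i$ is not joined to $S_R$, we declare the state \emph{killed}. A state does not record $k$, which is why the spectrum will not depend on $k$.

Let $R'=\Lambda R$. A state $s$ at radius $R$ and a field on $A(R,R')$ with boundary values $f$ determine a state at radius $R'$. To obtain it, join those components of $\{\phi\ne0\}\cap A(R,R')$ that meet a common block of $\pi$. This induces a partition of $S_{R'}$, in which we mark the blocks that are joined to a marked block of $\pi$. The new state is killed if some marked block of $\pi$ is not joined to $S_{R'}$.

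Let $Q_R(s,\cdot)$ be the law of the new state under $\P_f^R$, with the killed outcomes discarded. By the Markov property, the states defined by $z_1,\dots,z_k$ at the radii $R,\Lambda R,\Lambda^2R,\dots$ form a killed Markov chain with kernels $Q_R,Q_{\Lambda R},\dots$

The first of the next two lemmas says that, up to a small error, all rows of $Q_R$ are dominated by one measure of bounded mass. The second draws the consequence for exterior powers. Norms of measures are total variation norms.

\begin{Lem}\label{lem:split}
For every $\eps>0$ there is $b<\infty$ with the following property. For all $R\ge2$ one can write $Q_R=Q'+Q''$, with non-negative kernels $Q',Q''$, and find a measure $\nu$ such that
\[
Q'(s,\cdot)\le\nu\ \text{ for all }s,\qquad \nu(W)\le b,\qquad Q''W\le\eps W.
\]
\end{Lem}

\begin{Lem}\label{lem:fredholm}
Let $Q=Q'+Q''$ be a sum of non-negative kernels between standard Borel spaces. Assume that $Q'(s,\cdot)\le\nu$ for all $s$, where $\nu$ has mass at most $b$, and that each $Q''(s,\cdot)$ has mass at most $\eps$. Then for all $j\ge1$ and every antisymmetric finite signed measure $\omega$ on $j$-tuples,
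\[
\|\omega Q^{\otimes j}\|\le C(b/\eps)\,(2\eps)^j\,\|\omega\|,\qquad\text{where }C(t)=\sup_{i\ge0}\frac{i^{i/2}t^i}{i!}<\infty.
\]
\end{Lem}

We first show how the lemmas imply the proposition.

\begin{proof}[Proof of Proposition~\ref{pro:det}]
Let $n$ be a large integer and $N=\Lambda^mn$. For an inner configuration $x$ of $k$ points, let $\mu_x$ be $n^{k\Delta}$ times the law of the state at radius $n$ defined by the vertices $[nx_i]$, with killed outcomes discarded.

For an outer configuration $y$ of $l$ points and a state $s=(f,\pi,\mathsf M)$ at radius $N$, let $F_y(s)$ be $N^{l\Delta}$ times the $\P_f^N$-probability of the following event: all marked blocks and all vertices $[Ny_i]$ are joined to each other, using $\pi$ and the field on $A(N,\infty)$. Then
\begin{equation}\label{eq:factor}
\mu_xQ_nQ_{\Lambda n}\cdots Q_{\Lambda^{m-1}n}F_y=n^{k\Delta}N^{l\Delta}\,\P\big(\text{all }[nx_i]\text{ and }[Ny_i]\text{ lie in one cluster}\big).
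\end{equation}
As $n\to\infty$ this converges to $\Lambda^{ml\Delta}\gamma_{k+l}(x,\Lambda^my)=\Gamma_{\Lambda^{-m}}(x,y)$, by \eqref{eq:gamma} and \eqref{eq:cov}.

We claim that, for suitable $C_k$ and all large $n$,
\begin{equation}\label{eq:ends}
\mu_x(W)\le w(x),\qquad F_y\le w(y)\,W.
\end{equation}
For the first bound, use Lemma~\ref{lem:arms} with $z_i=[nx_i]$ and $\rho_i=\lfloor n\,\sep(x)/8\rfloor$. The boxes are disjoint and lie in $B_{n-1}$, so $W$ is $\mathcal G$-measurable. The state is killed unless $\mathsf{Arm}$ occurs. Hence
\[
\mu_x(W)\le C^k\sep(x)^{-k\Delta}\,\E\Big[e^{\|\phi\|_n}\prod_i(1+Y_i)\Big],
\]
and the expectation is bounded in terms of $k$ by H\"older's inequality and \eqref{eq:subgauss}.

For the second bound, use Lemma~\ref{lem:arms} under $\P_f^N$, with $z_i=[Ny_i]$ and $\rho_i=\lfloor N\sep(y)/8\rfloor$. These boxes are disjoint and lie outside $B_{2N}$. On the $i$-th box, $|h_f|\le C|y_i|^{-2\Delta}N^{-\Delta}\|f\|_N$. Since $\rho_i\le N|y_i|$, we get $Y_i\le C\|f\|_N+Y_i^0$, where $Y_i^0$ is defined from $\psi$ and satisfies \eqref{eq:subgauss}. So $F_y(s)$ is at most $\sep(y)^{-l\Delta}(1+\|f\|_N)^l$ times a constant depending on $l$. This proves \eqref{eq:ends}.

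Now replace $\mu_x$ by $W\mu_x$, replace $F_y$ by $F_y/W$, and replace each kernel $Q(s,{\rm d}t)$ by $W(s)^{-1}Q(s,{\rm d}t)W(t)$. This does not change \eqref{eq:factor}. By Lemma~\ref{lem:split} and $W\geq1$, the new kernels satisfy the assumptions of Lemma~\ref{lem:fredholm}, with $W\nu$ in place of $\nu$, for every $\eps$. Their $j$-th tensor powers therefore have norm at most $\theta_j$ on antisymmetric measures, for some sequence $\theta_j>0$ that does not depend on the radius and satisfies $\theta_j^{1/j}\to0$.

The determinant of the quantities \eqref{eq:factor} for the pairs $(x^p,y^q)$ is obtained as follows. Start from the antisymmetric measure
\[
\omega=\sum_\sigma\mathrm{sgn}(\sigma)\,\mu_{x^{\sigma(1)}}\otimes\dots\otimes\mu_{x^{\sigma(j)}},\qquad\|\omega\|\le j!\prod_pw(x^p).
\]
Apply the $m$ tensor powers, each of which preserves antisymmetry, and integrate $F_{y^1}\otimes\dots\otimes F_{y^j}$. The result is bounded by the right-hand side of \eqref{eq:det}. Let $n\to\infty$.
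\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:split} and~\ref{lem:fredholm}}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Let $\xi$ be the field on $A(3R,R')$, and let $\mathcal N=\mathcal N(3R,R')$, which is a function of $\xi$. Consider a component of $\{\xi\ne0\}$ that meets $S_{R'}$ but not $S_{3R}$. Its trace on $S_{R'}$ is an unmarked block of the new state, whatever happens further inside. Every other block of the new state is a union of traces of crossing clusters.

The new state is therefore determined by $\xi$, a partition of the $\mathcal N$ crossing clusters, and a choice of marks for the parts. In other words, it belongs to a set $\Theta(\xi)$ of states which depends only on $\xi$, and
\begin{equation}\label{eq:count}
|\Theta(\xi)|\le(2\mathcal N)^{\mathcal N}.
\end{equation}

Let $D_f(\xi)$ be the density of the law of $\xi$ under $\P_f$ with respect to its law under $\P_0$. For $T,T'\ge1$ to be chosen, let $Q'(s,\cdot)$ be the part of $Q_R(s,\cdot)$ that comes from the event
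\[
G=\{\|f\|_R\le T,\ \mathcal N\le T',\ D_f(\xi)\le T'\},
\]
and let $Q''=Q_R-Q'$. For any set $U$ of states,
\[
Q'(s,U)\le\E_0\big[D_f\,1_G\,|\Theta(\xi)\cap U|\big]\le T'\,\E_0\big[1\{\mathcal N\le T'\}\,|\Theta(\xi)\cap U|\big]=:\nu(U).
\]
By \eqref{eq:count}, $\nu(W)\le T'(2T')^{T'}\E[\exp\|\psi\|_{R'}]$, which is bounded uniformly in $R$.

It remains to bound $Q''$. By Lemma~\ref{lem:gauss}(i) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Q''}
Q''W(s)\le Ce^{\|f\|_R/2}\,\P_f(G^{\mathsf c})^{1/2}=Ce^{-\|f\|_R/2}\,\P_f(G^{\mathsf c})^{1/2}\,W(s).
\end{equation}
Fix $T$ so large that $Ce^{-T/2}\le\eps$ and $\P(\|\phi\|_R\le T)\ge\frac12$ for all $R$. This settles the case $\|f\|_R>T$.

If $\|f\|_R\le T$, Lemma~\ref{lem:gauss}(ii) gives
\[
\P_f(D_f>T')\le\frac{e^{CT^2}}{T'},\qquad
\P_f(\mathcal N>T')^2\le e^{CT^2}\,\P_0(\mathcal N>T').
\]
It also gives the second inequality with $\P_f$ and $\P_0$ exchanged. Averaging the latter over $f=\phi|_{S_R}$ on the event $\{\|\phi\|_R\le T\}$, we get
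\[
\P_0(\mathcal N>T')^2\le2e^{CT^2}\,\P(\mathcal N>T').
\]
By \eqref{eq:tight}, it follows that $\P_f(G^{\mathsf c})\to0$ as $T'\to\infty$, uniformly in $R$ and in $\|f\|_R\le T$. For large $T'$ we conclude from \eqref{eq:Q''}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fredholm}]
Write $Q'(s,{\rm d}t)=\kappa(s,t)\nu({\rm d}t)$ with a jointly measurable $\kappa$ taking values in $[0,1]$. Expand $Q^{\otimes j}$ into $2^j$ terms, according to the set $I$ of coordinates on which $Q'$ acts. Fix $I$, let $i=|I|$, and first apply $Q'$ to the coordinates in $I$.

Let $F(t_I,s_{I^{\mathsf c}})$ be a measurable function with $|F|\le1$. Permuting the variables $s_I$ and using the antisymmetry of $\omega$, we obtain
\[
\iint\prod_{p\in I}\kappa(s_p,t_p)\,F\ \nu^{\otimes I}({\rm d}t_I)\,\omega({\rm d}s)
=\frac1{i!}\iint\det\big(\kappa(s_p,t_q)\big)_{p,q\in I}\,F\ \nu^{\otimes I}({\rm d}t_I)\,\omega({\rm d}s).
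\]
By Hadamard's inequality the determinant is at most $i^{i/2}$ in absolute value. The resulting measure thus has norm at most $(i^{i/2}b^i/i!)\|\omega\|$. Applying $Q''$ to the other coordinates multiplies the norm by at most $\eps^{j-i}$. So each of the $2^j$ terms has norm at most $C(b/\eps)\eps^j\|\omega\|$.
\end{proof}

\section{From determinants to the expansion}\label{sec:spectral}

This section proves Theorem~\ref{the:ope}. It uses only Proposition~\ref{pro:det}, scale covariance, and the following theorem of Hadamard \cite{Had}.

\medskip
\noindent\textbf{Hadamard's theorem.} \emph{Let $F(z)=\sum_{m\ge0}c_mz^m$ have positive radius of convergence, and put
\[
\ell_j=\limsup_{m\to\infty}\big|\det(c_{m+p+q})_{0\le p,q<j}\big|^{1/m}.
\]
Let $R_j\in(0,\infty]$ be the radius of the largest disc centred at $0$ to which $F$ extends meromorphically with at most $j$ poles, counted with multiplicity. Then $R_0R_1\cdots R_{j-1}=1/\ell_j$ for all $j\geq1$.}
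\medskip

Since $R_j$ is non-decreasing, $F$ is meromorphic on $\CC$ as soon as $\ell_j^{1/j}\to0$.

Let $V$ be the Banach space of formal sums $a=\sum_xa_x\mathbf e_x$ over inner configurations, with complex coefficients and norm $\|a\|=\sum_x|a_x|w(x)<\infty$. Define $V'$ in the same way from outer configurations. Set $(\mathbf e_x,\mathbf e_y)=\gamma_{k+l}(x,y)$. By \eqref{eq:det} with $j=1$ and $m=0$, this extends to a bounded bilinear form on $V\times V'$. For $r\in(0,1]$ define
\[
T_r\mathbf e_x=r^{k\Delta}\mathbf e_{rx},\qquad T'_r\mathbf e_y=r^{-l\Delta}\mathbf e_{y/r}.
\]
Since $\sep(rx)\ge r\,\sep(x)$ and $\sep(y/r)=\sep(y)/r$, these are semigroups of contractions. Scale covariance gives $(T_ra,b)=(a,T_r'b)$. We abbreviate $T=T_{1/\Lambda}$ and $T'=T'_{1/\Lambda}$. By multilinearity, \eqref{eq:det} becomes
\begin{equation}\label{eq:detV}
\big|\det\big((T^ma_p,b_q)\big)_{p,q\le j}\big|\le j!\,\theta_j^{\,m}\prod_p\|a_p\|\,\|b_p\|,\qquad a_p\in V,\ b_q\in V'.
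\end{equation}

\subsection{Finitely many slow modes}

Fix $a\in V$ and $b\in V'$, and let $c_m=(T^ma,b)$. Apply \eqref{eq:detV} to the vectors $T^pa$ and $(T')^qb$, $0\le p,q<j$. This gives $\ell_j\le\theta_j$. Hence
\[
F_{a,b}(z)=\sum_{m\geq0}c_mz^m
\]
extends to a meromorphic function on $\CC$.

For $L\in\R$, let $c_m^L$ be the $m$-th Taylor coefficient of the sum of the principal parts of $F_{a,b}$ at its poles in $\{|z|\le\Lambda^L\}$. Then $c_m^L$ is a finite linear combination of sequences $m^i\zeta^m$ with $|\zeta|\ge\Lambda^{-L}$, and
\begin{equation}\label{eq:rest}
\limsup_{m\to\infty}|c_m-c_m^L|^{1/m}<\Lambda^{-L}.
\end{equation}
These two properties characterize the sequence $c^L$. It follows that $(a,b)_L:=c_0^L$ is bilinear, that $c_m^L=(T^ma,b)_L$, and that $(T_ra,b)_L=(a,T_r'b)_L$. Define
\[
\Op_{\le L}=V\big/\{a:\ (a,b)_L=0\text{ for all }b\in V'\}.
\]
Every $T_r$ acts on this quotient. The eigenvalues of $T$ on it have modulus at least $\Lambda^{-L}$, because an eigenvector with eigenvalue $\zeta$ produces a non-zero sequence $c_m^L=\zeta^mc_0^L$.

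\begin{Lem}\label{lem:finite}
The space $\Op_{\le L}$ is finite-dimensional.
\end{Lem}

\begin{proof}
Suppose that the matrix $((a_p,b_q)_L)_{p,q\le j}$ is invertible. We must bound $j$. Let $U$ be the span of the vectors $T^ma_p$, and $U'$ the span of the vectors $(T')^mb_q$, for $m\geq0$. Divide each of the two spaces by the annihilator of the other for $(\cdot,\cdot)_L$, and keep the same names for the quotients.

There is a polynomial, with all roots of modulus at least $\Lambda^{-L}$, whose associated linear recurrence is satisfied by all $j^2$ sequences $m\mapsto(T^ma_p,b_q)_L$. This polynomial annihilates $T$ on $U$. So $U$ has finite dimension $j'\ge j$, and $U'$ is its dual. The matrix $A$ of $T$ on $U$ has all its eigenvalues of modulus at least $\Lambda^{-L}$.

Take representatives in $V$ and $V'$ of dual bases. By \eqref{eq:rest}, the matrix of $(T^m\cdot,\cdot)$ on these representatives is $A^m+E_m$, where $\limsup\|E_m\|^{1/m}<\Lambda^{-L}$. Hence $A^{-m}E_m\to0$, and for large $m$,
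\[
|\det(A^m+E_m)|\ge\tfrac12|\det A|^m\ge\tfrac12\Lambda^{-Lj'm}.
\]
Comparing with \eqref{eq:detV} gives $\theta_{j'}^{1/j'}\ge\Lambda^{-L}$. This holds for only finitely many $j'$.
\end{proof}

\begin{Lem}\label{lem:uniform}
For each $L$ there are $\eta>0$ and $C<\infty$ such that
\begin{equation}\label{eq:uniform}
\big|(T_ra,b)-(T_ra,b)_L\big|\le Cr^{L+\eta}\|a\|\,\|b\|,\qquad a\in V,\ b\in V',\ r\in(0,1].
\end{equation}
\end{Lem}

\begin{proof}
Let $\mathsf p$ be the characteristic polynomial of $T$ on $\Op_{\le L+1}$. By \eqref{eq:rest}, the sequence $\Lambda^{(L+1)m}(T^m\mathsf p(T)a,b)$ is bounded for each pair $a,b$. By the uniform boundedness principle it is bounded by $C\|a\|\|b\|$.

Let $\mathsf p^*(z)=z^{\deg\mathsf p}\mathsf p(1/z)$. The coefficient of $z^{m+\deg\mathsf p}$ in $\mathsf p^*F_{a,b}$ is $(T^m\mathsf p(T)a,b)$. So $\mathsf p^*F_{a,b}$ is holomorphic for $|z|<\Lambda^{L+1}$, and bounded by $C\|a\|\|b\|$ on each smaller disc. Choose $\eta\in(0,1)$ such that $\mathsf p^*$ has no zero with $\Lambda^L<|z|\le\Lambda^{L+\eta}$. The residue theorem gives
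\[
|c_m-c_m^L|=\Big|\frac1{2\pi}\oint_{|z|=\Lambda^{L+\eta}}F_{a,b}(z)\,z^{-m-1}\,{\rm d}z\Big|\le C\Lambda^{-(L+\eta)m}\|a\|\,\|b\|.
\]
This is \eqref{eq:uniform} for $r=\Lambda^{-m}$. For general $r$, write $r=\Lambda^{-m}t$ with $t\in(\Lambda^{-1},1]$, and replace $a$ by $T_ta$.
\end{proof}

\subsection{Proof of Theorem~\ref{the:ope}}

Fix $L$. Let $u(a)\in\Op_{\le L}$ be the class of $a$, and let $v(b)=(\cdot,b)_L\in\Op_{\le L}^*$. By \eqref{eq:uniform} with $r=1$, the form $(\cdot,\cdot)_L$ is bounded. So $u$ and $v$ are continuous and onto. Finite sums are dense in $V$ and $V'$, so we can choose finite sums $a_p$ and $b_q$ whose images form dual bases. In the corresponding coordinates, let $A$ be the matrix of $T$. By \eqref{eq:uniform},
\begin{equation}\label{eq:limit}
u(a)=\lim_{m\to\infty}A^{-m}\big((T^ma,b_q)\big)_q,\qquad
v(b)=\lim_{m\to\infty}\big((T^ma_p,b)\big)_p\,A^{-m},
\end{equation}
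uniformly for $a$ and $b$ in bounded sets.

By \eqref{eq:gamma}, $r\mapsto\gamma_{k+l}(rx,y)$ is a pointwise limit of Borel functions. Hence, by \eqref{eq:limit}, the matrix of $T_r$ on $\Op_{\le L}$ is a Borel function of $r$. These matrices form a semigroup, and they are invertible because $A$ is. They thus extend to a measurable one-parameter group. Such a group is continuous, so $T_r=r^D$ on $\Op_{\le L}$ for a matrix $D$. The eigenvalues of $D$ have real part at most $L$. Writing $u(x)=u(\mathbf e_x)$ and $v(y)=v(\mathbf e_y)$, we can restate \eqref{eq:uniform} as
\begin{equation}\label{eq:opeL}
r^{k\Delta}\gamma_{k+l}(rx,y)=\big\langle v(y),r^Du(x)\big\rangle+O\big(r^{L+\eta}w(x)w(y)\big).
\end{equation}

Let $\Op_\delta$ be the generalized eigenspaces of $D$, let $N_\delta=D-\delta$ on $\Op_\delta$, and let $u_\delta,v_\delta$ be the components of $u,v$. These objects do not depend on $L\ge\Re\delta$. Indeed, if $L'>L$, the characterization of $c^L$ shows that $(\cdot,\cdot)_L$ is the sum of the components of $(\cdot,\cdot)_{L'}$ with $\Re\delta\le L$. So $\Op_{\le L}$ is identified with the sum of the corresponding generalized eigenspaces in $\Op_{\le L'}$. We let $\Sigma$ be the set of all eigenvalues obtained as $L$ varies.

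This proves \eqref{eq:ope} for inner $x$ and outer $y$. For $t\leq 1$ we have
\[
t^{k\Delta}u(tx)=t^Du(x)\qquad\text{and}\qquad t^{-l\Delta}v(y/t)=v(y)\circ t^D,
\]
and we use these identities to extend $u$ and $v$ to all configurations. Given compact sets of $x$'s and $y$'s, there is a fixed $t$ for which all $tx$ are inner and all $y/t$ are outer, with bounded weights. The general case follows by scale covariance. \qed

\section{Smoothness and conformal blocks}\label{sec:blocks}

We now prove Theorem~\ref{the:blocks}, keeping the notation $u,v,D$ for a given $L$. We extend $T_r$ and $u$ linearly to finite sums $a$ of arbitrary configurations. A non-zero combination of the functions $r^\delta(\log r)^i$ with $\Re\delta\le L$ is not $o(r^L)$. Therefore Theorem~\ref{the:ope} gives
\begin{equation}\label{eq:kernel}
u(a)=0\iff(T_ra,\mathbf e_y)=o(r^L)\text{ locally uniformly in }y.
\end{equation}

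\subsection{Proof of Theorem~\ref{the:blocks}(i)}

Let $\tau_h$ denote translation by $h\in\R^d$. Then $T_r\tau_h=\tau_{rh}T_r$, and translation invariance gives
\[
(T_r\tau_ha,\mathbf e_y)=(T_ra,\mathbf e_{y-rh}).
\]
By \eqref{eq:kernel}, $\tau_h$ preserves the kernel of $u$. It thus induces a matrix $U(h)$ on $\Op_{\le L}$, and
\[
U(h+h')=U(h)U(h'),\qquad U(rh)=r^DU(h)r^{-D}.
\]
The second identity shows that $U$ is continuous along open rays. Together with the first, this gives $U(h)=e^{h\cdot P}$ for commuting matrices $P_1,\dots,P_d$ with $r^DP_\mu r^{-D}=rP_\mu$. So $P_\mu$ maps $\Op_\delta$ to $\Op_{\delta+1}$, and it is nilpotent on $\Op_{\le L}$.

Let $p\geq1$ be an integer and $L=\Delta+p$. Apply \eqref{eq:ope} with $k=1$ and $h=rx$, where $|x|=1$ or $x=0$. It reads
\begin{equation}\label{eq:taylor}
\gamma_{l+1}(h,y)=\big\langle v(y),e^{h\cdot P}u(0)\big\rangle+o(|h|^p),
\end{equation}
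locally uniformly in $y$. The main term is a polynomial in $h$ whose coefficients are locally bounded in $y$. By translation invariance and symmetry, the same holds around every configuration and in each of the $l+1$ variables.

Consequently the $p$-th finite difference of $\gamma_{l+1}$, with step $t$ in any one coordinate, is $O(|t|^p)$ locally uniformly. For $p=1$ this shows that $\gamma_{l+1}$ is continuous. For general $p$ it shows that the distributional derivatives $\partial_i^p\gamma_{l+1}$ are locally bounded, where $i$ runs over the $d(l+1)$ coordinates. The operator $\sum_i\partial_i^{2p}$ is elliptic, so $\gamma_{l+1}\in H^{2p}_{\rm loc}$ for all $p$. Hence $\gamma_{l+1}$ is smooth. Continuity of $u$ and $v$ now follows from \eqref{eq:limit}. \qed

\subsection{Proof of Theorem~\ref{the:blocks}(ii)}

Let $a$ be a test function on $\Conf(\R^d)$, and $b$ one on $\Conf(\R^d\setminus\{0\})$. We identify $a$ with $\int a(x)\mathbf e_x\,{\rm d}x$, and similarly for $b$. By continuity of $u_\delta$ and $v_\delta$, the vectors $u_\delta(a)$ fill $\Op_\delta$ and the vectors $v_\delta(b)$ fill $\Op_\delta^*$.

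Let $X$ be a generator of degree $s$, so that $T_rX=r^sXT_r$. For small $r$, the points carried by $T_ra$ stay away from those carried by $b$. Differentiating \eqref{eq:cov} then gives
\[
(T_rXa,b)=r^s(XT_ra,b)=-r^s(T_ra,Xb).
\]
Since \eqref{eq:ope} is locally uniform, we may integrate it to expand both sides. Comparing the coefficients of $r^{\delta+s}(\log r)^0$, we find
\[
\big\langle v_{\delta+s}(b),u_{\delta+s}(Xa)\big\rangle=-\big\langle v_\delta(Xb),u_\delta(a)\big\rangle.
\]
So $u_\delta(a)=0$ implies $u_{\delta+s}(Xa)=0$. Thus \eqref{eq:intertwine} defines a unique linear map $X:\Op_\delta\to\Op_{\delta+s}$. These maps inherit the commutation relations from the action on test functions. The generators of dilations and translations act as the maps $D$ and $P_\mu$ found above.

The Casimir element has degree $0$, so it preserves each finite-dimensional space $\Op_\delta$. Hence $\Op$ is the direct sum of its generalized eigenspaces. Each of these is a subrepresentation, and is the sum of its intersections with the spaces $\Op_\delta$. Among the non-zero intersections there is one with minimal $\Re\delta$. The $K_\mu$ lower $\delta$ by one, so its non-zero vectors are primary. \qed

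\section{The bottom of the spectrum}\label{sec:bottom}

Theorem~\ref{the:bottom} rests on a quantitative version of \eqref{eq:det} for $j=1$ and $j=2$.

\begin{Prop}\label{pro:rankone}
Let $x,x'$ be inner and $y,y'$ be outer configurations. Let $r=M^{-10}$ for an integer $M\to\infty$. Then
\[
\Gamma_r(x,y)=O(r^{0.99\Delta})\quad\text{and}\quad
\Gamma_r(x,y)\Gamma_r(x',y')-\Gamma_r(x,y')\Gamma_r(x',y)=O(r^{2.04\Delta}).
\]
In the first bound, $0.99$ can be replaced by any number smaller than $1$.
\end{Prop}

The idea is that the inner points are typically connected to each other near the origin, and the outer points far from it. The connection between the two groups is then a correlation of two signs, which is dominated by a single Gaussian mode.

\subsection{Two estimates on annuli}

\begin{Lem}\label{lem:twoarm}
For $\rho'\ge2\rho$, one has $\P(\mathcal N(\rho,\rho')\ge2)\le C(\rho/\rho')^{2\Delta}\log^2(\rho'/\rho)$.
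\end{Lem}

\begin{proof}
We use the loop soup of (P1). For $t'\ge2t$, the loops that meet both $B_t$ and $S_{t'}$ have total mass at most $C(t/t')^{2\Delta}$, see \cite[Lemma~2.7]{CS}. At a cost $C(\rho/\rho')^{2\Delta}$ we may therefore discard the loops that meet both $\tilde B_\rho$ and $A(\rho',\infty)$. The remaining loops form three independent families: those meeting $\tilde B_\rho$, those meeting $A(\rho',\infty)$, and the family $\mathcal L$ of those meeting neither.

Let $i\ge1$ be minimal such that the first family stays within radius $2^i\rho$. Let $i'\ge1$ be minimal such that the second stays outside radius $2^{-i'}\rho'$. A given value of $(i,i')$ has probability at most $C2^{-2\Delta(i+i')}$, and there are at most $C\log^2(\rho'/\rho)$ possible values. Put $t=2^{i+1}\rho$ and $t'=\lfloor2^{-i'-1}\rho'\rfloor$.

Suppose that $t<t'$. Between these radii the occupation field is that of $\mathcal L$. So two crossing clusters of $A(\rho,\rho')$ contain two distinct clusters of $\mathcal L$ joining $S_t$ to $S_{t'}$. Reveal the $\mathcal L$-clusters of the vertices of $S_t$ one by one, until one of them reaches $S_{t'}$. The remaining loops form a loop soup in the complement of the revealed clusters, which is dominated by a full loop soup. By (P2), used twice, two such clusters exist with probability at most $C(t/t')^{2\Delta}$.

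This bound is trivial when $t\ge t'$. Hence each value of $(i,i')$ contributes at most $C(\rho/\rho')^{2\Delta}$.
\end{proof}

\begin{Lem}\label{lem:chaos}
Let $\rho'\ge8\rho$. Let $\mathcal F$ and $\mathcal F'$ be generated by the field on $\tilde B_\rho$ and on $A(\rho',\infty)$ respectively.
\begin{enumerate}[(i)]
\item For $E\in\mathcal F$ and $E'\in\mathcal F'$, one has $\P(E\cap E')\le(\P(E)\P(E'))^{1/(1+\varrho)}$, where $\varrho=C(\rho/\rho')^\Delta$.
\item There are linear forms $\lambda$ on $L^2(\mathcal F)$ and $\lambda'$ on $L^2(\mathcal F')$ such that
\[
\big|\E[FF']-\lambda(F)\lambda'(F')\big|\le C(\rho/\rho')^{\Delta+1}\|F\|_2\|F'\|_2
\]
for all $F\in L^2(\mathcal F)$ and $F'\in L^2(\mathcal F')$ that are odd under $\phi\mapsto-\phi$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\mathcal H$ and $\mathcal H'$ be the Gaussian spaces spanned by the two fields, and let $\Pi:\mathcal H\to\mathcal H'$ be the orthogonal projection. The Brownian bridges on the cables of $\tilde B_\rho$ lie in the kernel of $\Pi$. So consider unit vectors $\xi=\sum_{z\in B_\rho}q(z)\phi_z$ and $\zeta\in\mathcal H'$. Then
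\[
\E[\xi\zeta]=\sum_zq(z)h(z),\qquad\text{where }h(z)=\E[\zeta\phi_z].
\]
The function $h$ is harmonic in $B_{\rho'-1}$. By the variance bound below \eqref{eq:subgauss}, $|h|\le C(\rho')^{-\Delta}$ on $B_{\rho'/2}$. Its gradient is therefore at most $C(\rho')^{-\Delta-1}$ on $B_{\rho'/4}$.

Since $\E[\xi^2]=1$, we have $|\sum qw|\le\mathcal E(w)^{1/2}$ for every finitely supported $w$. Let $\chi$ equal $1$ on $B_\rho$, vanish outside $B_{2\rho-1}$, and vary by at most $1/\rho$ along each edge. Taking $w=\chi$ and $w=\chi\cdot(h-h(0))$, and using $\Delta+1=d/2$, we get
\[
\Big|\sum_zq(z)\Big|\le C\rho^\Delta,\qquad
\Big|\E[\xi\zeta]-h(0)\sum_zq(z)\Big|\le C(\rho/\rho')^{\Delta+1}.
\]
So $\|\Pi\|\le C(\rho/\rho')^\Delta$, and $\Pi$ is within $C(\rho/\rho')^{\Delta+1}$ of an operator of rank one.

Conditional expectation from $L^2(\mathcal F)$ to $L^2(\mathcal F')$ acts as $\Pi^{\otimes p}$ on the $p$-th Wiener chaos, see \cite[Chapter~4]{Jan}. Item (i) is now Nelson's hypercontractive inequality, see \cite[Chapter~5]{Jan}. For (ii), only odd $p$ contribute. The term $p=1$ has the stated form. The terms $p\ge3$ contribute at most $\|\Pi\|^3\|F\|_2\|F'\|_2$, and $3\Delta\ge\Delta+1$.
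\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:rankone}]
Constants may now depend on the configurations. Let $n$ be large, $N=M^{10}n$ and $Z=n^{k\Delta}N^{l\Delta}$. Let $\mathsf{Conn}$ be the event that all $[nx_i]$ and $[Ny_i]$ lie in one cluster. Then $Z\,\P(\mathsf{Conn})\to\Gamma_r(x,y)$ as $n\to\infty$.

Apply Lemma~\ref{lem:arms} to all $k+l$ boxes used in the proof of \eqref{eq:ends}. For every event $E$ determined by the field on $A(n,N)$ and every $\eps\in(0,1)$, H\"older's inequality and \eqref{eq:subgauss} give
\begin{equation}\label{eq:decouple}
Z\,\P(\mathsf{Conn}\cap E)\le C\,\E\Big[1_E\prod_i(1+Y_i)\Big]\le C(\eps)\,\P(E)^{1-\eps}.
\end{equation}
The event $E=\{\mathcal N(n,N)\ge1\}$ contains $\mathsf{Conn}$ and has probability at most $Cr^\Delta$, by (P2). This proves the first bound, for $Z\,\P(\mathsf{Conn})$ and hence for its limit.

For the second bound we introduce two signs. Let $I$ be the sign of $\phi$ at $[nx_1]$ if all $[nx_i]$ lie in one component of $\{\phi\ne0\}\cap\tilde B_{Mn}$ and this component meets $S_n$. Otherwise let $I=0$. Let $J$ be the sign of $\phi$ at $[Ny_1]$ if all $[Ny_i]$ lie in one component of $\{\phi\ne0\}\cap A(N/M,\infty)$ and this component meets $S_N$. Otherwise let $J=0$. Both $|I|$ and $|J|$ are determined by $|\phi|$. So (P1) gives
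\[
\E[IJ]=\P(\mathsf{Conn},\ IJ\ne0).
\]

Let $K$ be a large fixed integer. On $\mathsf{Conn}\cap\{I=0\}$ we have $\mathcal N(n,Mn)\ge2$ and $\mathcal N(KMn,N)\ge1$. By Lemma~\ref{lem:twoarm}, (P2) and Lemma~\ref{lem:chaos}(i), these two events occur together with probability at most
\[
\big(CM^{-2\Delta}(\log M)^2\cdot(KMr)^\Delta\big)^{1/(1+CK^{-\Delta})}.
\]
Since $M^{-\Delta}r^\Delta=r^{1.1\Delta}$, this is $O(r^{1.08\Delta})$ if $K$ is large enough. Similarly, on $\mathsf{Conn}\cap\{J=0\}$ we have $\mathcal N(N/M,N)\ge2$ and $\mathcal N(n,\lfloor N/(KM)\rfloor)\ge1$, and the same bound holds. By \eqref{eq:decouple},
\begin{equation}\label{eq:signs}
Z\,\P(\mathsf{Conn})=Z\,\E[IJ]+O(r^{1.05\Delta}).
\end{equation}

Let $\tilde I_x$ be $n^{k\Delta}$ times the conditional expectation of $I$ given the field on $A(Mn,\infty)$. Let $\tilde J_y$ be $N^{l\Delta}$ times the conditional expectation of $J$ given the field on $\tilde B_{N/M}$. By the Markov property, these are odd functions of the field on $S_{Mn}$ and on $S_{N/M}$ respectively, and $Z\,\E[IJ]=\E[\tilde I_x\tilde J_y]$.

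The event $\{I\ne0\}$ implies $\mathsf{Arm}$ for the inner points, and $\{J\ne0\}$ implies it for the outer points. So Lemma~\ref{lem:arms} bounds $\|\tilde I_x\|_2$ and $\|\tilde J_y\|_2$ by a constant. Apply Lemma~\ref{lem:chaos}(ii) with $\rho=Mn$ and $\rho'=N/M$, whose ratio is $r^{0.8}$. Since $0.8(\Delta+1)\ge1.05\Delta$, we deduce from \eqref{eq:signs} that
\[
Z\,\P(\mathsf{Conn})=\lambda(\tilde I_x)\,\lambda'(\tilde J_y)+O(r^{1.05\Delta}).
\]
The $2\times2$ matrix of these quantities, indexed by $x,x'$ and $y,y'$, thus has entries $O(r^{0.99\Delta})$ and is within $O(r^{1.05\Delta})$ of a matrix of rank at most one. Its determinant is $O(r^{2.04\Delta})$, uniformly for large $n$. Let $n\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{the:bottom}}

(i) Take $L=\Delta$, and let $a_p,b_q$ be the finite sums chosen above \eqref{eq:limit}. The matrix $G_r$ of the pairings $(T_ra_p,b_q)$ is $r^D+O(r^{\Delta+\eta})$. For each eigenvalue $\delta$ of $D$ we have $\|r^D\|\ge r^{\Re\delta}$. The first bound of Proposition~\ref{pro:rankone}, with exponent arbitrarily close to $\Delta$, therefore shows that all eigenvalues on $\Op_{\le\Delta}$ have real part equal to $\Delta$.

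If $\dim\Op_{\le\Delta}\ge2$, the second exterior power of $r^D$ has norm at least $r^{2\Delta}$. That of $G_r$ differs from it by $o(r^{2\Delta})$. This contradicts the second bound of Proposition~\ref{pro:rankone}, by which all $2\times2$ minors of $G_r$ are $O(r^{2.04\Delta})$. So $\dim\Op_{\le\Delta}\le1$.

Since $T_r\mathbf e_0=r^\Delta\mathbf e_0$ and $\gamma_2>0$, the vector $\Phi=u(0)$ is non-zero and satisfies $D\Phi=\Delta\Phi$. It therefore spans $\Op_{\le\Delta}=\Op_\Delta$. Write $u(x)=\alpha(x)\Phi$. Taking $x=0$ in \eqref{eq:ope} gives $\langle v(y),\Phi\rangle=\gamma_{l+1}(0,y)$. So \eqref{eq:opeL} is the expansion in \eqref{eq:leading}, with $c=\eta$. The formula for $\alpha$ follows from the case $l=1$ and scale covariance. Its value for $k=2$ follows from \eqref{eq:23}.

\medskip

(ii) By \eqref{eq:taylor}, for every homogeneous polynomial $\mathsf q$ of degree $p$,
\begin{equation}\label{eq:desc}
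\big\langle v_{\Delta+p}(y),\mathsf q(P)\Phi\big\rangle=\mathsf q(\nabla_h)\gamma_{l+1}(h,y)\big|_{h=0}.
\end{equation}
From \eqref{eq:23} and $\Delta+2-d=-\Delta$ one computes
\[
\nabla_h^2\,\gamma_3(h,y_1,y_2)=-\Delta^2\,\frac{|y_1-y_2|^2}{|h-y_1|^2|h-y_2|^2}\,\gamma_3(h,y_1,y_2)\ne0.
\]
So $P^2\Phi\ne0$. It lies in $\Op_{\Delta+2}=\Op_{d/2+1}$.

By (i), $\Phi$ is primary. It is also annihilated by the generators of rotations, since $\Op_\Delta$ is one-dimensional. The commutation relations then show that $K_\mu P^2\Phi$ is a multiple of $(2\Delta+2-d)P_\mu\Phi$, which is zero. Thus $P^2\Phi$ is primary, and the subrepresentation it generates is spanned by its descendants. This subrepresentation does not contain $\Phi$. An invariant complement would be the sum of its intersections with the spaces $\Op_\delta$. It would then contain $\Phi$, and hence $P^2\Phi$, which is impossible. So $\Op$ is not completely reducible.

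Finally, let $\Psi$ be the average of $u_{\Delta+2}(e,-e)$ over unit vectors $e$. By \eqref{eq:23}, the average of $r^{2\Delta}\gamma_3(re,-re,z)$ equals
\[
2^{-\Delta}C_{\rm DV}\,r^\Delta|z|^{-2\Delta}\Big(1-\Delta\big(1-\tfrac2d\big)\frac{r^2}{|z|^2}+O(r^4)\Big).
\]
So $\langle v_{\Delta+2}(z),\Psi\rangle$ is a non-zero multiple of $|z|^{-d}$, which is not harmonic in $z$. By \eqref{eq:desc} with $l=1$, this pairing is harmonic in $z$ for every descendant of $\Phi$. Hence $\Psi$ is not a descendant of $\Phi$. \qed

\end{document}
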